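\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\CC}{\mathbf{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cc}{\mathcal{C}}
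\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tw}{\tilde{w}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}

\title[Breuil-Mézard for wild types]{The Breuil-Mézard conjecture for regular wildly ramified types of depth one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Breuil-Mézard identities of cycles for the regular inertial types of depth one, including the supercuspidal ones. The result holds for every split reductive group with connected center and Coxeter number $h$, over every unramified $p$-adic field with $p>2h+1$, for all regular Hodge types and all residual representations. The same cycles also describe the crystalline deformation rings. The proof is local.
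\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$, and let $G$ be a split reductive group with dual group $\hat G$. Given a $G$-valued mod $p$ representation $\ov\rho$ of the Galois group of $K$, a regular Hodge type $\mu$ and an inertial type $\tau$, there is a ring $R(\mu,\tau,\ov\rho)$ classifying the potentially crystalline lifts of $\ov\rho$ with these types (\cite{Kis08}, \cite{Bal}). The Breuil-Mézard conjecture (\cite{BM}, \cite{EG14}) predicts that the cycle of its special fiber is a linear function of a mod $p$ representation of $\hat G(\O_K)$ built from $\mu$ and $\tau$. David and Rozensztajn (\cite{DR}) formulate it for $\PGL_n$ and reduce it to the case of $\GL_n$. They ask for an extension to other groups, and point to the inertial types as the difficulty.

For wildly ramified types, the results we know of concern groups of small rank, and they use automorphic forms or the $p$-adic Langlands correspondence. See \cite{Kis09} and \cite{Pas} for $\GL_2(\Q_p)$, and \cite{GK} and \cite{BLL} for $\GL_2$ and $\GL_3$ in minimal weight. In arbitrary rank there are results for generic tame types (\cite{LLLM}, \cite{FLH}), and for crystalline representations of small weight (\cite{Bar}, \cite{PY}). These rely on Breuil-Kisin modules with at most tame descent data, which do not see wild types.

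In this article we treat a class of wild types in arbitrary rank. We call $\tau$ \emph{regular of depth one} if it takes its values in a maximal torus, is trivial on the upper ramification groups of index $>1$, and has a wildly ramified composition with every root. For $\GL_n$ this means that $\tau$ is a sum of $n$ characters of conductor dividing $p^2$, with distinct restrictions to wild inertia. Such a type determines an unramified maximal torus of $\hat G$ and a representation $\Theta(\tau)$ of $\hat G(\O_K)$ (Paragraph \ref{deftypes}). It is supercuspidal when the torus is elliptic. For the trivial type we let $\Theta(\tau)$ be trivial. We write $V(\mu-\eta)$ for the algebraic representation attached to $\mu$. Our main result is the following (Theorem \ref{main}).

\begin{theo*}
Assume that $K$ is unramified, that $G$ has connected center, and that $p>2h+1$, where $h$ is the Coxeter number. For every $\ov\rho$ there are cycles $\cc_L(\ov\rho)$, indexed by the Serre weights $L$, such that
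\[
Z(R(\mu,\tau,\ov\rho)/\varpi)=\sum_L\,[\ov{\Theta(\tau)}\otimes V(\mu-\eta):L]\ \cc_L(\ov\rho)
\]
for every regular Hodge type $\mu$, and every $\tau$ which is regular of depth one or trivial.
\end{theo*}

There is no bound on $\mu$, and no genericity condition on $\ov\rho$ or on the tame part of $\tau$. The theorem falls short of the full conjecture in two ways: it does not cover the other inertial types (see Remark \ref{higher}), and we do not prove that the $\cc_L(\ov\rho)$ are effective.

The main new tool is a substitute for Wach modules. These exist for representations that become crystalline in the cyclotomic tower (\cite{Be04}, \cite{BB}), which excludes supercuspidal types. Using Dwork's exponential, we show that the $(\varphi,\Gamma)$-module of a representation of type $\tau$ still contains a natural $\Gamma$-stable lattice. Frobenius has an essential singularity on this lattice. The singularity is diagonal in a basis that diagonalizes $\Gamma$ on a small disc, so we can remove it by regluing along a circle, and this regluing is trivial modulo $\varpi$. In this way the representations of type $(\mu,\tau)$ become the fixed points of a correspondence on a smooth formal scheme, whose fibers are flag varieties.

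The cycle of the fixed points is then a trace, which we compute in characteristic $p$ by equivariant localization. The use of localization and of affine Springer actions for the Breuil-Mézard conjecture is due to Feng and Le Hung (\cite{FLH}), and degenerations of flag varieties were used by Bartlett (\cite{Bar}). Our correspondences lie in a twisted form of the space of triples of \cite{BFN}, and our paving argument is modelled on \cite{GKM}.

\subsection{Plan of the article}

In Section \ref{phigamma} we fix conventions on $(\varphi,\Gamma)$-modules and bound the dimension of their moduli stack.

In Section \ref{trace} we construct and compute a trace map with values in the cycles on this stack.

In Section \ref{types} we construct the lattices attached to regular types of depth one.

In Section \ref{rings} we show that the cycles of the deformation rings are traces.

In Section \ref{BM} we deduce the theorem and specialize it to $\PGL_n$.

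\subsection{Notation}

From now on $K$ is unramified of degree $d$ over $\Q_p$, with residue field $\F_q$. We write $\Gamma_K\supset I_K\supset P_K$ for its Galois, inertia and wild inertia groups. Uniformizers correspond to geometric Frobenius elements, and the cyclotomic character has Hodge-Tate weight $1$.

The coefficient field $E$ is finite over $\Q_p$ and is enlarged when needed. It has ring of integers $\O$, uniformizer $\varpi$ and residue field $\F$. It contains $K$ and an element $\pi$ with $\pi^{p-1}=-p$.

The group $G$ is split over $\Z_p$, has connected center, and is not a torus. So $\hat G$ has simply connected derived group. We fix $T\subset B\subset G$. We let $h$ be the largest Coxeter number of a simple factor, and we always assume $p>2h+1$.

We write $\bG$, $\bB$, $\bT$ for the products of copies of $G$, $B$, $T$ indexed by the embeddings $K\to E$, and $\sigma$ for the cyclic shift induced by Frobenius. Let $N=\dim\bG/\bB$, let $W$ be the Weyl group of $\bG$, and let $\Lambda=X_*(\bT)$. The elements of $\tilde W=\Lambda\rtimes W$ are written $X^\nu w$, and we set $\sgn(X^\nu w)=\sgn(w)$. Fix a $\sigma$-invariant $\eta\in\Lambda$ with $\langle\alpha,\eta\rangle=1$ for all simple roots $\alpha$.

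A regular Hodge type is a strictly dominant $\mu\in\Lambda$. For $\lambda$ dominant, $V(\lambda)$ is the dual Weyl module of highest weight $\lambda$, seen as a representation of $\hat G(\F_q)$ over $\F$. We write $K_0$ for the Grothendieck group of such representations, and $\Sigma$ for its basis of Serre weights.

\section{$(\varphi,\Gamma)$-modules with $G$-structure}
\label{phigamma}

\subsection{Definitions}
\label{pairs}

Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $K$, and let $\gamma$ be the generator corresponding to $1+p$. The Lubin-Tate group of $Z^p+pZ$ is isomorphic to the multiplicative group, and we use the coordinate $X=Z^{p-1}$. So $\varphi(X)=X(X+p)^{p-1}$. Put
\[
Q_1=X+p,\qquad Q_{n+1}=\varphi(Q_n).
\]
In $\Z_p[[X]]$, the element $\gamma(X)/X-1$ generates $(Q_1)$, and $\gamma^p(X)/X-1$ generates $(Q_1Q_2)$. The $p^{n-1}$ zeros of $Q_n$ have absolute value $|p|^{1/p^{n-1}}$. They form a single cycle under $\gamma$, whose multiplier is not a root of unity.

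Let $R$ be a $\varpi$-adically complete $\O$-algebra, and let $\mathbf{A}_R$ be the $\varpi$-adic completion of $R((X))$. The action of $\varphi$ on $\bG(\mathbf{A}_R)$ includes the shift $\sigma$. Accordingly $\varphi(X^\nu w)=X^{p\sigma\nu}\sigma(w)$ on $\tilde W$. We write
\[
g*A=A^{-1}g\,\gamma(A).
\]
A \emph{pair} over $R$ is an element $(g,A)$ of $\bG(\mathbf{A}_R)^2$ with $\varphi(g)*A=g$, such that $g$ defines a continuous action of $\Gamma$. It gives an étale $(\varphi,\Gamma)$-module with $G$-structure, in which $\gamma$ has matrix $g$ and $\varphi$ has matrix $A^{-1}$. A change of basis $k$ replaces it by $(g*k,\varphi(k)^{-1}Ak)$. Continuity holds whenever $g\in\bG(R[[X]])$ is unipotent modulo $(\varpi,X)$. We label the factors of $\bG$ so that the crystalline characters of Hodge type $\mu$ are given by $A=Q_1^\mu$, up to a constant.

Let $\X$ be the stack of étale $(\varphi,\Gamma)$-modules with $G$-structure (\cite{EG23}, \cite{Lin23}, \cite{Min}). It is a formal algebraic stack, and $\X_{\mathrm{red}}$ is of finite type over $\F$. Its points over finite fields are the Galois representations, and the lifting rings $R^\square(\ov\rho)$ are versal rings. So an $N$-dimensional cycle $Z$ on $\X_{\mathrm{red}}$ pulls back to a cycle $Z(\ov\rho)$ of dimension $N+\dim G$ on $\spec R^\square(\ov\rho)/\varpi$.

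The ring $R(\mu,\tau,\ov\rho)$ is the $\O$-flat potentially crystalline quotient of $R^\square(\ov\rho)$. For $\mu$ regular, its generic fiber is regular of dimension $N+\dim G$, or empty (\cite[\S3.3]{BG}).

\subsection{The dimension of the reduced stack}

The next bound is in \cite{EG23} for $\GL_n$. See \cite{Lin25} and \cite{Lin26} for classical groups and for fields of large degree. We give a proof that covers all the cases we need.

\begin{prop}
\label{dim}
We have $\dim\X_{\mathrm{red}}\le N$.
\end{prop}

\begin{proof}
By the Lang-Weil estimates, it is enough to show that the number of representations $\rho:\Gamma_K\to G(\F')$ is $O(|\F'|^{\dim G+N})$, as $\F'$ runs over the finite extensions of $\F$. A tame representation is a pair $(t,s)$ with $t$ semisimple and $sts^{-1}=t^q$. There are finitely many classes of such $t$, so these pairs form a variety of dimension $\dim G$.

Let $\rho$ be wild. The tuple $(\log u)_{u\in\rho(P_K)}$ of elements of $\g=\operatorname{Lie}G$ is unstable. Let $\nu$ be an optimal cocharacter (\cite{Kem}), with parabolic $P=LU$, grading $\g=\oplus\,\g_j$ and $\uu=\g_{>0}$. Let $m>0$ be the lowest degree occurring in the tuple. Up to conjugacy there are finitely many possible $(\nu,m)$. As $P$ is canonical, $\rho$ takes its values in $P$, and its projection $\rho_L$ to $L$ is tame.

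The cocharacter $\nu$ is also optimal for the tuple $(x_u)$ of the components of degree $m$ (\cite[\S1]{RR}). So the centralizer of $(x_u)$ lies in $P$. As $p>2h$, we have $\operatorname{Ad}(\exp\xi)=\exp(\operatorname{ad}\xi)$ for nilpotent $\xi$. Hence
\begin{equation}
\label{kempf}
\text{no nonzero $\xi\in\g_{-j}$ with $j>0$ commutes with all the $x_u$.}
\end{equation}

Consider the scheme of lifts of $\rho_L$ to $P$ that send $P_K$ into $\exp\g_{\ge m}$. Put $M=\uu/\g_{\ge m}$. The tangent space at $\rho$ consists of the cocycles with values in $\uu$ whose class in $H^1(M)$ is unramified. By the Euler characteristic formula, its dimension is $\dim\uu+d\dim\g_{\ge m}+c$, where $c$ is the dimension of the cokernel of $H^1_{ur}(M)\to H^2(\g_{\ge m})$.

Let $H^1_f(M)$ be the annihilator of $H^1_{ur}(M^*(1))$. It contains $H^1_{ur}(M)$ with codimension $d\dim M$. The cokernel of $H^1_f(M)\to H^2(\g_{\ge m})$ is dual to the space of $\xi\in H^0((\g/\g_{>-m})(1))$ whose coboundary in $H^1(M^*(1))$ is unramified. Such a $\xi$ lifts to a $P_K$-invariant element of $\g/\g_{\ge0}$. By \eqref{kempf} it has no component of degree $<-m$. Therefore $c\le d\dim M+h^0(\g_{-m}(1))$, and the tangent space has dimension at most
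\[
(d+1)\dim\uu+h^0(\g_{-m}(1)).
\]
The group $\Gamma_K$ is topologically finitely generated and $U$ is nilpotent. So these schemes are cut out by equations of bounded degree in a fixed affine space, and the dimension bound gives a point count which is uniform in $\rho_L$.

It remains to count the triples $(t,s,\xi)$ with $\rho_L=(t,s)$ and $\xi\in H^0(\g_{-m}(1))$. The centralizer of $t$ in $L$ has finitely many orbits on each eigenspace of $t$ in $\g_{-m}$. This is Richardson's argument (\cite{Ric}): nilpotent orbits are separable and finite in number, and a comparison of tangent spaces shows that each orbit of the centralizer is open in the intersection of the eigenspace with a nilpotent orbit. For given $(t,\xi)$, the possible $s$ form at most one coset of the stabilizer of $(t,\xi)$. So the triples form a variety of dimension at most $\dim L$. Adding $\dim\uu$ for the choice of $P$, we get the exponent $\dim G+d\dim\uu\le\dim G+N$.
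\end{proof}

So an identity between $N$-dimensional classes on $\X_{\mathrm{red}}$ is an identity of cycles. We write $Z_N$ for the group of these cycles.

\section{A trace map in characteristic $p$}
\label{trace}

In this section everything is over $\F$, and Chow groups have complex coefficients.

\subsection{The space of correspondences}

An affine root is a pair $a=(\alpha,n)$, where $\alpha$ is a root of $\bG$ or $0$. Its root group is $u_a(t)=u_\alpha(tX^n)$. For $\alpha=0$ we use $\nu(1+tX^n)$ instead, with $\nu$ in a basis of $\Lambda$. The depth of $a$ at $z\in\Lambda\otimes\Q$ is $a(z)=\langle\alpha,z\rangle+n$, and $\bG_{z,r}$ is the corresponding Moy-Prasad subgroup of the loop group. If $k\in\bG_{z,r}$, then $k^{-1}\gamma(k)\in\bG_{z,r+1}$.

Put $x=\eta/h$ and $y=px$. Then $\I=\bG_{x,0}$ and $\I'=\bG_{y,0}$ are Iwahori subgroups, and $\varphi(\bG_{x,r})\subset\bG_{y,pr}$. Let $\I^+=\bG_{x,1/h}$, and let $\Fl$ be the affine flag variety of $\I$. We define
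\[
\cH=\{(g,A\I)\in\I^+\times\Fl:\ \varphi(g)*A\in\I^+\}.
\]
An element $k\in\I$ acts on $\cH$ by $(g*k^{-1},\varphi(k)A\I)$. Over a bounded part of $\Fl$, the condition involves only a finite-dimensional quotient of $\I^+$. So there are equivariant Chow groups $\CH^{\I}_m(\cH)=\CH^{\bT}_m(\cH)$ (\cite{EdG}), where $m$ is the dimension relative to $\I^+$.

\subsection{Localization}

We identify $\bT$ with $\varphi(\bT)$, which acts on $\Fl$. Let $S$ be the equivariant Chow ring of a point. Pushing forward to $\I^+\times\Fl$ and localizing at the fixed points of $\Fl$ gives a map
\[
\loc:\CH^{\bT}_*(\cH)\to\CH^{\bT}_*(\Fl)\to\operatorname{Frac}(S)\rtimes\tilde W.
\]

\begin{prop}
\label{injective}
The map $\loc$ is injective.
\end{prop}

\begin{proof}
Write $\gamma(X^{-1})-X^{-1}=c_1(1+c_2X+\cdots)$, with $c_1\ne0$. Applying $(\gamma-1)^{p-1}$ to this series gives $\gamma^p(X^{-1})-X^{-1}$, which has valuation $p$. As $\gamma-1$ kills constants and raises valuations, we get $c_2\ne0$.

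Write $g\in\I^+$ as a product $\prod u_a(g_a)$ ordered by depth at $x$, and put
\[
k(g)=\prod_{a=(\alpha,n)}u_{(\sigma\alpha,\,pn-1)}(-g_a/c_1)\in\bG_{y,p/h-1},\qquad g^\sharp=\varphi(g)*k(g)\in\bG_{y,p/h}.
\]
Fix $\tw\in\tilde W$, and let $\cH_{\tw}$ be the part of $\cH$ above the $\I'$-orbit of $\tw$. Let $D$ be the finite set of affine roots with $a(y)>0$ whose root group is not in $\tw\I^+\tw^{-1}$. A point of the orbit is uniquely of the form $k(g)k\tw\I$, where $k=\prod_{a\in D}u_a(k_a)$ is ordered by depth at $y$. Write
\[
g^\sharp*k\in\Bigl(\prod_{a\in D,\ a(y)>1}u_a(e_a)\Bigr)\,\tw\I^+\tw^{-1}.
\]
Then $\cH_{\tw}$ is defined by the equations $e_a=0$.

We say that the variable $g_a$ has level $pa(x)+1$, and that $k_a$ has level $a(y)+1$. Adding $t$ to a variable of level $m$ multiplies $g^\sharp*k$, modulo $\bG_{y,m+}$, by
\[
u_{(\sigma\alpha,\,pn+1)}(-c_2t)\ \text{ for }g_{(\alpha,n)},\qquad u_{(\alpha,\,n+1)}(-nc_1t)\ \text{ for }k_{(\alpha,n)}.
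\]
In the second case this follows from $g^\sharp*k\in\bG_{y,1+}$. In the first case the terms in $X^{pn}$ cancel by the choice of $k(g)$, and all commutators contribute in depth at least $m-2+p/h>m$.

Let $a=(\alpha,n+1)\in D$ with $a(y)>1$. If $p\nmid n$, we attach to $a$ the variable $k_{(\alpha,n)}$. If $p\mid n$, we attach to it $g_{(\sigma^{-1}\alpha,n/p)}$. Then $e_a$ is a nonzero multiple of this variable, plus a polynomial in variables of lower level. So $\cH_{\tw}$ is a graph over a linear representation of $\bT$, and the eliminated variables have nonzero $\bT$-weights.

It follows that the closures of the $\cH_{\tw}$ generate $\CH_*^{\bT}(\cH)$ over $S$. Their images under $\loc$ are triangular for the closure order, with nonzero diagonal coefficients. So these images are linearly independent.
\end{proof}

\subsection{The trace}

\subsubsection{Definition}
\label{deftrace}

Let $\cP\supset\I$ be a parahoric subgroup with pro-unipotent radical $\cP^+$. Define $\cH_{\cP}$ as $\cH$, with $(\cP,\cP^+)$ in place of $(\I,\I^+)$. Put $\K_n=\bG_{z,n}$, where $\cP\subset\bG_{z,0}$, and take $z=0$ when possible. Let $\tilde Y$ be a bounded closed subscheme of the loop group, stable under $\varphi(\cP)$ on the left and $\cP$ on the right. For $n$ large, we have
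\begin{equation}
\label{contract}
A^{-1}\varphi(\K_i)A\subset\K_{i+1}\quad\text{for all $i\ge n$ and all $A$ in $\tilde Y$ or $\gamma(\tilde Y)$.}
\end{equation}

Consider the scheme of $(g,A)\in\cP^+/\K_n\times\tilde Y/\K_n$ with $\varphi(g)*A\in\cP^+$. It has two maps, $g$ and $\varphi(g)*A$, to the smooth scheme $\cP^+/\K_n$. Let $\W_n$ be their equalizer. By \eqref{contract} and successive approximation, a point of $\W_n$ lifts to a pair, uniquely up to a unique change of basis in $\K_n$. So $\W=[\W_n/(\cP/\K_n)]$ classifies the $(\varphi,\Gamma)$-modules with a $\cP$-lattice for which $g\in\cP^+$ and $A\in\tilde Y$. Such lattices form a bounded closed subscheme of a partial affine flag variety, so $\W\to\X$ is projective. These arguments are those of \cite[\S2]{PR}.

Given $a\in\CH_N^{\cP}(\cH_{\cP})$, take its Gysin pullback along the diagonal of $\cP^+/\K_n$. This is an $N$-dimensional class on $\W$. We denote its pushforward by $\Tr_{\cP}(a)\in Z_N\otimes\CC$. It does not depend on $\tilde Y$. It does not depend on $\K_n$ either, because by \eqref{contract} the additional equations at a deeper level are solved by the additional variables.

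\subsubsection{The trace property}

Consider the regular immersion $i$ and the smooth proper map $q$ in
\[
[\I^+/\I]\xleftarrow{\ i\ }[\cP^+/\I]\xrightarrow{\ q\ }[\cP^+/\cP],
\]
where the groups act by $*$. The operations $u=i_*q^*$ and $v=q_*i^!$ can be applied to a correspondence on the side of $g$, or on the side of $\varphi(g)*A$. We indicate the side by an index $1$ or $2$, and operations on different sides commute.

Let $c$ be a class with level $\I$ on the first side and $\cP$ on the second. Then
\begin{equation}
\label{cyclic}
\Tr_{\I}(u_2c)=\Tr_{\cP}(v_1c),
\end{equation}
and the same holds with the sides exchanged. Indeed, Gysin maps commute with proper pushforward, so both terms are the pushforward of the pullback of $c$ along $(i,q):[\cP^+/\I]\to[\I^+/\I]\times[\cP^+/\cP]$.

Let $\delta\in S$ be the product of the positive roots. Let $J$ be the set of $a\in\CC[\tilde W]$ such that $\delta^{-1}a\in\loc(\CH_N^{\bT}(\cH))$. By Proposition \ref{injective}, $\Tr_{\I}$ defines a linear map $\Tr:J\to Z_N\otimes\CC$. Put $\e=\sum_{w\in W}\sgn(w)w$.

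\begin{lemm}
\label{traceprop}
The space $J$ contains $X^{-\eta}\e$. For $a\in J$ and $\tw\in\tilde W$, the elements $a\tw$ and $\varphi(\tw)a$ are in $J$, and $\Tr(a\tw)=\sgn(\tw)\Tr(\varphi(\tw)a)$.
\end{lemm}

\begin{proof}
We have $\varphi(\I^+)*X^{-\eta}\subset\bG_{0,1}$. So $\cH$ contains $\I^+\times X^{-\eta}\bG/\bB$, whose localization is $(-1)^N\delta^{-1}X^{-\eta}\e$.

Let $\cP$ be attached to a simple affine reflection $s$, whose root has gradient $\alpha$. The normal weight of $i$ is $\alpha$. The fiber $\cP/\I$ of $q$ has tangent weights $-\alpha$ and $\alpha$ at its two fixed points. Hence for $b\in\CH^{\I}_N(\cH)$,
\[
\loc(u_2v_2b)=\loc(b)(s-1),\qquad\loc(u_1v_1b)=(\varphi(s)-1)\loc(b).
\]
By \eqref{cyclic} both classes have trace $\Tr_{\cP}(v_1v_2b)$. If $\tw$ has length zero, the change of basis by $\tw$ preserves $\cH$ and the trace, and replaces $\loc(b)$ by $\varphi(\tw)^{-1}\loc(b)\tw$. Applying it on one side only also preserves $\cH$. These elements generate $\tilde W$. The sign comes from $\varphi(\tw)\delta^{-1}=\sgn(\tw)\delta^{-1}\varphi(\tw)$.
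\end{proof}

\subsection{Computation of the trace}

For $c\in\CC[\Lambda]$ put $\Alt(c)=\sum_w\sgn(w)w(c)$, and let $\Delta(\mu)=\Alt(X^\mu)$. For $w\in W$, let $\hat T_w$ be the maximal torus of $\hat G$ over $\F_q$ whose Frobenius acts on $\Lambda$ by $\varphi w^{-1}$, after restriction of scalars to $\F_p$. The character group of $\hat T_w(\F_q)$ is $\Lambda/(\varphi w^{-1}-1)\Lambda$. We write $\theta_\nu$ for the class of $\nu$, and put
\[
\Ind(X^\nu w)=\Ind_{\hat T_w(\F_q)}^{\hat G(\F_q)}\theta_\nu.
\]

\begin{prop}
\label{compute}
There is a linear map $\cc:K_0\otimes\CC\to Z_N\otimes\CC$ such that, for $\mu$ strictly dominant and $\tw\in\tilde W$:
\begin{enumerate}
\item if $\Delta(\mu)\e\in J$, its trace is $|W|\,\cc(V(\mu-\eta))$;
\item if $\Delta(\varphi\mu)\tw\in J$, its trace is $\cc(\Ind(\tw)\otimes V(\mu-\eta))$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal R=\CC[\Lambda]^W$, and let $\fa\subset\mathcal R$ be the ideal generated by the $z-\varphi(z)$. The points of $\mathcal R/\fa$ are the $\varphi$-stable $W$-orbits in $\spec\CC[\Lambda]$. They consist of points of finite order prime to $p$. As the derived group of $\hat G$ is simply connected, they correspond to the semisimple classes of $\hat G(\F_q)$. At each of them the eigenvalues of $\varphi$ on the cotangent space have absolute value at least $p$, so $\mathcal R/\fa$ is reduced. Thus Brauer characters identify $\mathcal R/\fa$ with $K_0\otimes\CC$. As $\mathcal R$ is central in $\CC[\tilde W]$, Lemma \ref{traceprop} shows that $\Tr$ kills $\fa J$.

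The map $\varphi$ is étale, and injective on points of order prime to $p$. So it is an automorphism of $\CC[\Lambda]/\fa\CC[\Lambda]$. The set $J'=\{c\in\CC[\Lambda]:c\,\e\in J\}$ contains $X^{-\eta}$, and is stable under $\mathcal R$ and $\varphi(\CC[\Lambda])$. So $J'+\fa\CC[\Lambda]=\CC[\Lambda]$. By Nakayama's lemma, $z_0\CC[\Lambda]\subset J'$ for some $z_0\in1+\fa$. The formula $a\mapsto\Tr(z_0a)$ therefore extends $\Tr$ to $J+\CC[\Lambda]\e\CC[\tilde W]$, with the same trace property.

Define $\cc(z)=|W|^{-1}\Tr(z\Delta(\eta)\e)$ for $z\in\mathcal R/\fa$. Then (1) is Weyl's character formula. The trace property for the elements of $W$ gives
\begin{equation}
\label{alt}
\Tr(c\,\e)=\cc(\Alt(c)/\Delta(\eta)).
\end{equation}

The $\mathcal R$-module $\CC[\Lambda]$ is free, and the pairing $\langle a,b\rangle=\Alt(ab)/\Delta(\eta)$ is perfect (\cite[Proposition 1.6]{KL}). Dual bases $(a_i)$ and $(b_i)$ satisfy $\sum a_i\e b_i=\Delta(\eta)$ in $\CC[\tilde W]$. Write $\tw=X^\nu w$. Then $\e\,b_i\tw=\sgn(w)\,\e\,w^{-1}(b_iX^\nu)$. By the trace property and \eqref{alt}, we get for $z\in\mathcal R$
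\[
\Tr(z\Delta(\eta)\tw)=\cc\bigl(\sgn(w)\,z\,\xi\bigr),\qquad \xi=\sum_i\langle a_i,\varphi w^{-1}(b_iX^\nu)\rangle.
\]
Here $\xi$ is the trace of the $\mathcal R/\fa$-linear endomorphism $c\mapsto\varphi w^{-1}(cX^\nu)$ of $\CC[\Lambda]/\fa\CC[\Lambda]$.

We evaluate $\xi$ at a semisimple class. The fiber of the module is a sum, over the points $t$ of the $W$-orbit, of the coinvariant algebras of the stabilizers $W_t$. Only the points $t\in\hat T_w(\F_q)$ contribute. Let $M_t$ be the centralizer of $t$, and let $\epsilon$ denote $-1$ to the power of the $\F_q$-rank. By Steinberg's formula for the order of a finite reductive group, $t$ contributes
\[
\theta_\nu(t)\,\epsilon_{M_t}\epsilon_{\hat T_w}\,|M_t(\F_q)|_{p'}\,/\,|\hat T_w(\F_q)|.
\]
(So $\xi$ is a Deligne-Lusztig character, and this is a form of Jantzen's formula for its reduction.) The Steinberg character $\mathrm{St}=\Delta(p\eta)/\Delta(\eta)$ takes the value $\epsilon_{\hat G}\epsilon_{M_t}|M_t(\F_q)|_p$ at $t$, and $\sgn(w)=\epsilon_{\hat G}\epsilon_{\hat T_w}$. So $\sgn(w)\,\mathrm{St}\cdot\xi$ is the character of $\Ind(\tw)$. Finally $\Delta(\varphi\mu)=\varphi(\chi)\,\mathrm{St}\,\Delta(\eta)$, where $\chi$ is the character of $V(\mu-\eta)$, and $\varphi(\chi)\equiv\chi$ modulo $\fa$. This gives (2).
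\end{proof}

\section{Regular types of depth one}
\label{types}

\subsection{Definition}
\label{deftypes}

\begin{defi}
An inertial type $\tau$ is regular of depth one if it takes its values in $T$ up to conjugacy, is trivial on $I_K^v$ for $v>1$, and $\alpha\circ\tau$ is nontrivial on $P_K$ for every root $\alpha$.
\end{defi}

The centralizer of $\tau(P_K)$ has identity component $T$. Its component group is a $p$-subgroup of the Weyl group, so it is trivial. In particular a potentially semi-stable representation of type $\tau$ is potentially crystalline.

An extension of $\tau$ to the Weil group therefore normalizes $T$. Its action on $T$ defines an unramified maximal torus $\hat T_\tau$ of $\hat G$ over $\O_K$. The Langlands correspondence for tori attaches to $\tau$ a character $\chi_\tau$ of $\hat T_\tau(\O_K/p^2)$. Let $\theta_\tau$ be its reduction, which is a character of $\hat T_\tau(\F_q)$.

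Extend $\chi_\tau$ to the inverse image of $\hat T_\tau(\F_q)$ in $\hat G(\O_K/p^2)$, trivially on the root part of the kernel of reduction. Let $\Theta(\tau)$ be the induced representation of $\hat G(\O_K/p^2)$. This is Gérardin's representation (\cite{Ger}). It is irreducible, and for $\GL_n$ it is the usual type attached to $\tau$. By construction,
\begin{equation}
\label{redtype}
\ov{\Theta(\tau)}=\Ind_{\hat T_\tau(\F_q)}^{\hat G(\F_q)}\theta_\tau.
\end{equation}

From now on we fix such a $\tau$ and a regular Hodge type $\mu$. As $p>2h+1$, we can also fix $r\in p^{\Q}$ with
\[
|p|^{1/2p}<r<|\pi|^{h/p},
\]
and we put $r_0=r^p$. The disc $|X|\le r_0$ contains the zero of $Q_1$ and no zero of $Q_2$. The disc $|X|\le r$ contains the zeros of $Q_2$ and no zero of $Q_3$. The map $\varphi$ sends the second disc to the first.

\subsection{The $(\varphi,\Gamma)$-module of the type}

\begin{prop}
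\label{model}
There is a representation of $\Gamma_K$ extending $\tau$ which is given by a pair $(g_0,f\tw)$ over $\O$, with the following properties.
\begin{enumerate}
\item We have $\tw=X^\nu w$, where $w$ stands for a constant lift, and $\Ind(\tw)=\ov{\Theta(\tau)}$.
\item We have $g_0\in\bT(\O[[X]])$. The element $\kappa=g_0(0)$ is $1$ modulo $\pi$, and $|\alpha(\kappa)-1|=|\pi|$ for every root $\alpha$.
\item We have $g_0\,\gamma(g_0)\cdots\gamma^{p-1}(g_0)\equiv1$ modulo $Q_2$.
\item The element $f$ is a $\bT$-valued power series in $X^{-1}$, with $|f-1|<1$ on $|X|\ge r$.
\end{enumerate}
\end{prop}

\begin{proof}
We first treat characters of a finite unramified extension $K'$ of $K$, with residue field $k'$.

\emph{Tame characters.} Given an integral weight $\nu$, there is a unique weight $\kappa'$ with coefficients in $\Z_{(p)}$ such that $(1-\varphi)\kappa'=\nu$. Consider the pair
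\[
g=(\gamma(X)/X)^{\kappa'},\qquad A=X^\nu(1+p/X)^{(1-p)\sigma\kappa'}.
\]
Its $m$-th power is trivial if $m\kappa'$ is integral, so it defines a character of order prime to $p$. This character has the same reduction as the crystalline character $A=Q_1^\nu$, so it corresponds to the character $\nu$ of $k'^\times$. Here $g(0)\equiv1$ modulo $p$, and (3) and (4) are clear.

\emph{Additive cocycles.} Put $\ell=p^{-1}\log(1+p/X)$, so that $\ell\equiv X^{-1}$ modulo $p$. The series $\gamma(Q_1/X)/(Q_1/X)$ lies in $1+p\Z_p[[X]]$ and has constant term $(1+p)^{1-p}$. So $(\gamma-1)\ell$ is a unit of $\Z_p[[X]]$. Moreover $\varphi-1$ is bijective on $X\O_{K'}[[X]]$. Hence for $b_0\in\O_{K'}$ there are unique $c\in\O_{K'}$ and $b\in\O_{K'}[[X]]$ with
\[
b(0)=b_0,\qquad(\varphi-1)b=(\gamma-1)a,\qquad a=c\ell.
\]
Modulo $p$, the pair $(a,b)$ is a cocycle in the Herr complex, and it defines some $\xi\in\Hom(\Gamma_{K'},\F_p)$. Assume that $\xi$ is unramified. Then $b\equiv(\gamma-1)z$ and $a\equiv(\varphi-1)z$ up to a constant, for some $z\in k'((X))$. As $a$ has at most a simple pole modulo $p$, the series $z$ has no pole, so $b_0\equiv0$. Counting dimensions, $b_0\mapsto\xi$ is an isomorphism $k'\to\Hom(\O_{K'}^\times,\F_p)$.

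\emph{Characters of order $p$.} Dwork's series $\vartheta(Y)=\exp(\pi(Y-Y^p))$ has its $n$-th coefficient of valuation at least $n(p-1)/p^2$ (\cite{Dw}). So the formula
\[
\mathrm E(z)=\vartheta(z)\exp\bigl(\pi(z^p-\varphi(z))\bigr)
\]
makes sense for $z$ in the $p$-adic completion of $\O_{K'}((X))$. Formally $\mathrm E(z)=\exp(\pi(z-\varphi(z)))$. The map $\mathrm E$ turns sums into products, since the required identity for $\vartheta$ is an identity of convergent power series. It commutes with $\varphi$ and $\gamma$, and $\mathrm E(z)\equiv1+\pi z$ modulo $\pi^2$.

So $(\mathrm E(b),\mathrm E(-a))$ is a pair. Its $p$-th power is obtained from the trivial pair by the change of basis $\exp(-p\pi a)$. It therefore defines a character with values in the $p$-th roots of unity, which is $1\pm\pi\xi$ modulo $\pi^2$. We obtain in this way all the characters of $\O_{K'}^\times$ of order $p$.

We have $\mathrm E(b)\in(\O_{K'}\otimes\O)[[X]]$, with constant term $1+\pi b_0$ modulo $\pi^2$, and $b_0$ is a unit if the character is ramified. This gives (2). For (3), put $b'=\sum_{i<p}\gamma^i(b)$. Its value at a zero of $Q_2$ is a trace in a wildly ramified extension, so it is divisible by $p$. At such a point we may therefore write $\mathrm E(b')=\exp(-\pi(\gamma^p-1)a)=1$. For (4), on $|X|=r$ we have $|a|\le r^{-1}<p^{(p-1)/p^2}$ and $|a^p-\varphi(a)|\le|p|r^{-2p}<1$.

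\emph{Descent.} Take $K'$ large enough that it splits $\hat T_\tau$, and that a lift of finite order of the Frobenius element of the Weyl group has order dividing $[K':K]$. Both constructions are additive and equivariant for $\Gal(K'/K)$. Tensor them with $X_*(T)$, on which $\Gal(K'/K)$ acts as on the characters of $\hat T_\tau$. We choose an invariant $\nu$ giving $\theta_\tau$. We also choose an invariant $b_0$ giving $\tau|_{P_K}$, which is possible because $K'/K$ is unramified. The product of the two pairs is then invariant, and descends to the required pair over $K$. Property (1) follows from \eqref{redtype}.
\end{proof}

\begin{rema}
\label{fixed}
Let $n\ge2$. By (3), there is a $\bT$-valued $k$ on the formal neighborhood of the zeros of $Q_n$ with $g_0*k=1$. Indeed (3) gives a solution modulo $Q_n$, and $\gamma-1$ is bijective on $Q_n^iE[X]/Q_n^{i+1}$ for $i\ge1$. The fixed points of a loop rotation of infinite order on a regular Schubert cell form a flag variety. So the $\gamma$-stable modifications of $g_0$ along $Q_n$, in a regular relative position $\lambda$, are exactly the $k\,b\,Q_n^\lambda$ with $b\in\bG$.
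\end{rema}

\subsection{Lattices in representations of type $\tau$}

Let $C$ be a finite local $E$-algebra. Integral objects over $C$ are taken over a large enough finite flat $\O$-subalgebra $C^\circ$. The groups $\I$, $\I'$, $\I^+$ and $\K_n$ are defined over $\O$ by the same affine roots as before. We put $\cB=\kappa\,\I^+$.

\begin{defi}
\label{adapted}
A pair $(g,A)$ over $C^\circ$ is adapted if $g\in\cB$, if $A$ converges on $r\le|X|<1$, and if there are $b\in\bT(C)$ and a $\bG$-valued meromorphic function $H$ on the open unit disc such that:
\begin{enumerate}
\item $g*H=g_0$, and $AHb=\varphi(H)f\tw$ on $r\le|X|<1$;
\item $H$ is holomorphic outside the zeros of the $Q_n$ for $n\ge2$, and $H(0)\in\bB$;
\item at the zeros of $Q_2$, the element $H^{-1}$ lies in the Schubert cell of $\sigma\mu$.
\end{enumerate}
\end{defi}

This notion is invariant under changes of basis in $\I$.

\begin{prop}
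\label{lattices}
\begin{enumerate}
\item The representation defined by an adapted pair is potentially crystalline of type $(\mu,\tau)$.
\item An isomorphism between adapted pairs lies in $\bG(C^\circ[[X]][1/p])$, and its value at $0$ lies in $\bB$.
\item After enlarging $E$, every potentially crystalline $\rho:\Gamma_K\to G(\O)$ of type $(\mu,\tau)$ comes from an adapted pair.
\end{enumerate}
\end{prop}

\begin{proof}
We use Berger's results (\cite{Be02}, \cite{Be08}). Let $D$ be the $(\varphi,\Gamma)$-module of a representation over the Robba ring, and let $t$ be the usual period. The module $D_{\mathrm{pcris}}$ and its Galois action are computed from the $\Gamma$-module $D[1/t]$. In the potentially crystalline case, $D$ is obtained from the module attached to $D_{\mathrm{pcris}}$ by modifications along the $Q_n$ for $n\gg0$. With our labelling, the Hodge type is $\mu$ exactly when their relative positions are the $\sigma^{n-1}\mu$.

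(1) By the equation for $\varphi(H)$, the relative position of $H^{-1}$ at $Q_n$ is $\sigma^{n-1}\mu$ for all $n\ge2$. So $H$ identifies $D[1/t]$ with the module $(g_0,f\tw b^{-1})$ after inverting $t$. The action of $\Gamma$ on this module is that of Proposition \ref{model}, which gives the result.

(2) Let $k$ be the isomorphism, which is overconvergent, and let $H$, $H'$ be attached to the two pairs. Then $H^{-1}kH'$ is an automorphism of the $\Gamma$-module $g_0$ with $t$ inverted. It comes from an automorphism of $D_{\mathrm{pcris}}$ commuting with $\tau$. So it is $\bT$-valued, and then it is constant. Hence $k$ is meromorphic on the disc, with $k(0)\in\bB$ and with poles only along finitely many $Q_n$, $n\ge2$. The relation $\varphi(k)A'=Ak$ on $r\le|X|<1$ removes these poles by descending induction on $n$. So $k$ is holomorphic and bounded.

(3) The Weil representation of $\rho$ extends $\tau$, so it differs from that of Proposition \ref{model} by an unramified cocycle with values in $T$. Hence $D$ is a modification of $(g_0,f\tw b^{-1})$ along the $Q_n$, $n\gg0$, for some $b\in\bT(E)$. By Remark \ref{fixed}, pullback by Frobenius is a bijection between the $\gamma$-stable modifications along $Q_n$ and along $Q_{n+1}$, in the relevant positions, for every $n\ge2$. So the family of modifications extends to all $n\ge2$. It defines a $\Gamma$-equivariant torsor $\mathcal N$ on the open disc, which extends $D$.

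By \cite[Proposition 6.5]{Ked}, an invertible matrix over the Robba ring is the product of one that is invertible on the disc and one that is invertible over the bounded Robba ring. So $\mathcal N$ and the overconvergent module of $\rho$ glue to a torsor on $\O[[X]][1/p]$. The integral structure of $\rho$ extends this torsor to the punctured spectrum of $\O[[X]]$. It then extends to $\O[[X]]$ by \cite[Théorème 6.13]{CS}, and it is trivial there. The result is $\Gamma$-stable, and it remains to choose a basis for which $H(0)\in\bB$.
\end{proof}

\section{Deformation rings as traces}
\label{rings}

The goal of this section is the following result, where $\tw$ is as in Proposition \ref{model}.

\subsection{Statement}

\begin{theo}
\label{astraces}
The elements $\Delta(\varphi\mu)\tw$ and $\Delta(\mu)\e$ are in $J$, and for every $\ov\rho$,
\[
Z(R(\mu,\tau,\ov\rho)/\varpi)=\Tr(\Delta(\varphi\mu)\tw)(\ov\rho),\qquad
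|W|\,Z(R(\mu,\mathbf 1,\ov\rho)/\varpi)=\Tr(\Delta(\mu)\e)(\ov\rho).
\]
\end{theo}

We use two conventions. First, $\cB$ is regarded as the formal scheme $\spf\O\langle z_1,z_2,\dots\rangle$, with $\bT$ acting linearly. Its special fiber is $\I^+$. The constructions below are made for its points in flat $\varpi$-adically complete algebras $R$, so that they apply to the universal point.

Second, to do equivariant intersection theory on an affine formal scheme of finite type with a $\bT$-action, we replace it by the spectrum of its ring of $\bT$-finite functions. This ring is finitely generated over a ring of restricted power series, and has the same completion. So the theory over a regular base applies (\cite[\S6.2]{EdG}).

\subsection{Regluing along a circle}

Embed $\bG$ in a general linear group, with $\bT$ diagonal. Let $z\in\{x,y\}$. A monomial $aX^n$ in a matrix entry of weight $\beta$ has depth $n+\langle\beta,z\rangle$. We give it the norm $|a|s^{n+\langle\beta,z\rangle}$, and write $\|\cdot\|_{z,s}$ for the resulting norm on the circle $|X|=s$. After adjoining $X^{1/h}$ and conjugating by $X^z$, this is the usual supremum norm. So an element of $\bG$ at distance $<1$ from the identity is a product of root and torus elements of at most the same size, and the size of a commutator is at most the product of the sizes. Put $\varepsilon=r_0^{1/h}<|\pi|$.

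\begin{lemm}
\label{split}
Let $g\in\cB(R)$ and $c\in\bT(R)$ with $|c-1|\le\varepsilon$. There is $H=H(c,g)\in\I^+(R[1/p])$, with $\|H-1\|_{x,r_0}<1$, such that
\[
(cg)*H=c\,g_0\,e,
\]
where $e=e(c,g)$ is $\bT$-valued, $e(0)=1$ and $\|e-1\|_{x,r_0}\le\varepsilon$. The construction is functorial and $\bT$-equivariant. Any element of $\I(R[1/p])$ which makes $cg$ diagonal is the product of $H$ and a $\bT$-valued series.
\end{lemm}

\begin{proof}
We have $\|\kappa^{-1}g-1\|_{x,r_0}\le\varepsilon$. Suppose that $cg$ has been brought to the form $c\kappa\,\psi\prod u_\alpha(\xi_\alpha)$, where $\psi$ is $\bT$-valued of size $\le\varepsilon$ and the root part has size $\varepsilon'\le\varepsilon$. Change the basis by $\prod u_\alpha(\zeta_\alpha)$, where $(1-\alpha(c\kappa)^{-1})\zeta_\alpha=-\xi_\alpha$. This element has size $\varepsilon'/|\pi|$. The linear terms cancel. The operator $\gamma-1$ has norm at most $r_0\le\varepsilon$, so its contribution, like that of the commutators, has size at most $\varepsilon'\varepsilon/|\pi|$. Hence the process converges.

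For the last assertion, look at the root term of least depth in the quotient of two solutions. It is killed by an element of the form $\alpha(c\kappa)(1+p)^{n}-1$, which is invertible in $R[1/p]$.
\end{proof}

As $\gamma$ fixes the point $X=-p$, the value $e(-p)$ can be computed from any diagonalization that converges on $|X|\le r_0$. We have $|e(-p)-1|\le\varepsilon|p|/r_0$, and $e(-p)$ is analytic in $c$ on the ball of radius $\varepsilon$. So
\begin{equation}
\label{lipschitz}
|e(c,g)(-p)-e(c',g)(-p)|\le(|p|/r_0)\,|c-c'|,\qquad\text{where }|p|/r_0<1.
\end{equation}
There is therefore a unique $c=c(g)$ with $c\cdot e(c,g)(-p)=1$. From now on $c$, $H$ and $e$ refer to this choice. As $\varphi(X)\equiv-p$ modulo $Q_2$, it gives
\begin{equation}
\label{monodromy}
\varphi(ce)\equiv1\pmod{Q_2}.
\end{equation}

On the circle $|X|=r$ we have $\|\varphi(H)f-1\|_{y,r}<1$. By successive approximation we get a unique factorization in $\bG$
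\[
\varphi(H)f=F_-F_+,\qquad\|F_\pm-1\|_{y,r}<1,
\]
where the monomials of $F_--1$ have depth $\le0$ at $y$, and those of $F_+-1$ have depth $>0$. The element $F_-$ converges on $r\le|X|\le1$, and it is $1$ modulo $\varpi$. The element $F_+$ converges on $0<|X|\le r$ and lies in $\I'(R[1/p])$. Put
\[
\Psi(g)=\varphi(cg)*F_-,\qquad g_1=\varphi(g_0)*f=g_0*\tw^{-1}\in\bT(\O[[X]]).
\]
Then
\begin{equation}
\label{psi}
\Psi(g)*F_+=\varphi(ce)\,g_1.
\end{equation}
The definition shows that the Laurent series $\Psi(g)$ has integral coefficients, and \eqref{psi} shows that it has no monomial of negative depth. So $\Psi$ is a morphism $\cB\to\I'$, and $\Psi\equiv\varphi$ modulo $\varpi$.

\subsection{A family of flag varieties}
\label{family}

Let $\Fl_\O$ classify the $\bG$-torsors on the affine line with a $\bB$-reduction at $0$ and a trivialization outside $XQ_2=0$. It is ind-projective over $\O$ (as in \cite{PZ}), with special fiber $\Fl$. Its generic fiber is the product of an affine flag variety at $0$ and of $p$ affine Grassmannians at the zeros of $Q_2$. The generic fiber contains the flag variety
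\[
Y_0=\{(\tw,\ b\,Q_2^{\sigma\mu}):b\in\bG\}.
\]
Let $\mathcal G$ be the group of jets along $XQ_2$, to a large finite order, of the smooth group scheme on the line which is $\I'$ at $0$ and $\bG$ elsewhere. Let $Y\subset\Fl_\O$ be the closure of the $\mathcal G$-orbit of $Y_0$.

By \eqref{monodromy} and the argument of Remark \ref{fixed}, there is a $\bT$-valued $k$ along $Q_2$ with $(\varphi(ce)g_1)*k=1$. It is unique once we fix its value modulo $Q_2$, which we do independently of $g$. Let $j(g)\in\mathcal G(R[1/p])$ be given by $F_+$ at $0$ and by $F_+k$ along $Q_2$. We consider the family of the flag varieties $j(g)Y_0$.

Let $A\in\bG(R[[X]][1/XQ_2])$ have its class in $j(g)Y_0$. By \eqref{psi}, $\Psi(g)*A$ has no pole after inverting $p$, and hence has no pole. Its value at $0$ lies in $\bB$, with torus part $c'\kappa$, where $c'=w^{-1}\sigma(c)$. So
\[
g':=c'^{-1}\,(\Psi(g)*A)\in\cB(R),\qquad g'\equiv\varphi(g)*A\pmod\varpi.
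\]

\begin{lemm}
\label{fixedpoints}
Over $C^\circ$, the map $(g,A)\mapsto(g,F_-A)$ sends the solutions of $g'=g$ to adapted pairs. If $C$ is a field, every adapted pair is obtained in this way.
\end{lemm}

\begin{proof}
Assume $g'=g$, and put $H_1=A^{-1}F_+\tw$. It is meromorphic on $|X|\le r$, with poles only along $Q_2$, and $H_1(0)\in\bB$. Write $\phi=w^{-1}\varphi$ on $\bT$-valued functions. By \eqref{psi}, we have $(c'g)*H_1=c'g_0\,\phi(e)$. As $\varphi(X)$ vanishes at $-p$, this gives $e(c',g)(-p)=1$. By \eqref{lipschitz},
\[
|c-1|\le(|p|/r_0)|c-c'|\le(|p|/r_0)|c-1|.
\]
So $c=1$, and $(g,F_-A)$ is a pair.

By Lemma \ref{split}, on $|X|\le r_0$ we can write $H_1=Hb\psi$, with $b\in\bT(C)$, and $\psi$ a $\bT$-valued function such that $\psi(0)=1$. The product $\psi_\infty=\prod_{i\ge0}\phi^i(\psi)$ converges on this disc. Put $H_\infty=H\psi_\infty$. Then $H_\infty b=H_1\phi(\psi_\infty)$. This formula extends $H_\infty$ to $|X|\le r$, and on the circle it reads
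\[
(F_-A)H_\infty b=\varphi(H_\infty)f\tw.
\]
This equation in turn extends $H_\infty$ meromorphically to the open unit disc. We have $g*H_\infty=g_0e'$ with $e'=\phi(e')$ and $e'(0)=1$, so $e'=1$. Hence $H_\infty$ satisfies Definition \ref{adapted}.

Conversely, let $(g,A_1)$ be adapted, with function $H_\infty$. Then $e(1,g)(-p)=1$, so $c(g)=1$. Write $H_\infty=H\psi$ on $|X|\le r_0$, and put $A=F_-^{-1}A_1$. On the circle, $A=F_+\varphi(\psi)\tw b^{-1}H_\infty^{-1}$. So $A$ is meromorphic on the disc, with poles only along $XQ_2$. It has integral coefficients, so it lies in $\bG(C^\circ[[X]][1/XQ_2])$. Its class at $0$ is that of $F_+\tw$. Along $Q_2$ it is a $\gamma$-stable modification of $\Psi(g)$ in relative position $\sigma\mu$. So its class lies in $j(g)Y_0$, as in Remark \ref{fixed}.
\end{proof}

\subsection{Reduction to finite type}

\subsubsection{The correspondence}

Using a $\bT$-equivariant polynomial section, write $g=g_nk$ with $g_n\in\cB/\K_n$ and $k\in\K_n$. The coordinates of $j(g)$ are restricted power series, so $j'=j(g)j(g_n)^{-1}$ tends to $1$ as $n$ grows. Fix $n$ so large that $j'$ is integral and trivial modulo $\varpi$, and that \eqref{contract} holds for the inverse image $\tilde Y$ of $Y$ in the loop group. We lift $j'$ equivariantly to an element of $\I'$ which is trivial modulo $\varpi$.

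Let $\cH^\flat\subset\cB/\K_n\times Y$ be the flat closure of the family $j(g_n)Y_0$. The closure of the family $j(g)Y_0$ is the translate of $\cH^\flat\times\K_n$ by $j'$. So Paragraph \ref{family} shows that the special fiber of $\cH^\flat$ lies in $\cH$. Let $a\in\CH_N^{\bT}(\cH)$ be its class.

\begin{lemm}
\label{class}
We have $\loc(a)=\delta^{-1}\Delta(\varphi\mu)\tw$.
\end{lemm}

\begin{proof}
Restrict to the fixed section $g_n=\kappa$. Gysin maps commute with specialization, so the image of $a$ in $\CH_N^{\bT}(\Fl)$ is the specialization of $[j(\kappa)Y_0]$. The element $j(\kappa)$ is $\bT$-valued. So the fixed points are the classes of $Q_2^{v\sigma\mu}\tw$ for $v\in W$, and the product of the tangent weights at such a point is $\sgn(v)\delta$. As $Q_2\equiv X^p$ modulo $p$, this point specializes to $X^{v\varphi\mu}\tw$.
\end{proof}

\subsubsection{The fixed points}

The formal scheme $\tilde Y$ is affine, so $\tilde Y/\K_n$ is affine if $n$ is large. We can then choose a section $\tilde Y/\K_n\to\tilde Y$ which is equivariant for changes of basis in $\bT$. Let $\mathcal S$ be the inverse image of $\cH^\flat$ in $\cB/\K_n\times\tilde Y/\K_n$. It is an affine formal scheme, flat and of finite type over $\O$, with smooth generic fiber.

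On $\mathcal S\times\K_n$ we have $g=g_nk$ and $A=j'A^\flat$, where $A^\flat$ is given by the section. Write $g'=g'_nk'$. The endomorphism $k\mapsto k'^{-1}k$ of $\mathcal S\times\K_n$ over $\mathcal S$ is an automorphism modulo $\varpi$, by \eqref{contract}. By flatness it is an automorphism. So the equation $k'=k$ has a unique solution over $\mathcal S$. Substituting it, we let $U\subset\mathcal S$ be defined by $g'_n=g_n$, and we let $U^{\mathrm{fl}}$ be the $\O$-flat part of $U$.

By construction, the special fiber of $U$ is the part of $\W_n$ lying over $\cH^\flat$. The Gysin pullback of $[\mathcal S\otimes\F]$ along the diagonal is the class on $\W_n$ which defines $\Tr_{\I}(a)$. By Lemma \ref{fixedpoints}, $(g,F_-A)$ is a pair over $U^{\mathrm{fl}}$, so it defines a map $U^{\mathrm{fl}}\to\X$.

\begin{lemm}
\label{slice}
Every adapted pair over the ring of integers of a finite extension of $E$ comes from a point of $U$, after a change of basis in $\K_n$.
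\end{lemm}

\begin{proof}
For each change of basis $k\in\K_n$, Lemma \ref{fixedpoints} gives a solution of $g'=g$, and hence an element $j'^{-1}A$ of $\tilde Y$. It differs from the chosen section by an element of $\K_n$. This defines an endomorphism of the formal scheme $\K_n$. Modulo $\varpi$ it is a translate of $k\mapsto A^{-1}\varphi(k)^{-1}Ak$, so it is an automorphism by \eqref{contract}. Take the $k$ which maps to $1$.
\end{proof}

\subsection{Proof of Theorem \ref{astraces}}

\subsubsection{The wild case}

Fix $\ov\rho$, and let $\tilde U=U^{\mathrm{fl}}\times_\X\spf R^\square(\ov\rho)$. It is formally smooth over $U^{\mathrm{fl}}$, of relative dimension $\dim G$. It maps to the space of $\I$-lattices with a basis modulo $\K_n$ in the universal $(\varphi,\Gamma)$-module. By Paragraph \ref{deftrace} this map is a closed immersion modulo the maximal ideal of $R^\square(\ov\rho)$, so it is a closed immersion.

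By Proposition \ref{lattices}~(1), the $C$-points of $\tilde U$ map to points of $R(\mu,\tau,\ov\rho)[1/p]$. By (2), their lattice is determined by their image. So the tangent spaces of the generic fiber of $\tilde U$ have dimension at most $\dim G+N+\dim\I/\K_n$. Letting $\ov\rho$ vary, the tangent spaces of the generic fiber of $U$ have dimension at most $N+\dim\I/\K_n$. This is the dimension of the generic fiber of $\mathcal S$ minus the number of equations. Hence the generic fiber of $U$ is smooth and is cut out transversally.

The Gysin pullback of $[\mathcal S]$ is therefore the sum of $[U^{\mathrm{fl}}]$ and a class supported in the special fiber. Specialization kills the second term and commutes with Gysin maps. So the class on $\W_n$ defining $\Tr_{\I}(a)$ is $[U^{\mathrm{fl}}\otimes\F]$.

The formal scheme $\tilde U$ is reduced and $\O$-flat. By Lemma \ref{slice}, its set of points in finite extensions of $\O$ is stable under $\I/\K_n$. So $\tilde U$ is stable under this smooth group, and it descends to a closed formal subscheme of the affine flag variety of the universal module. This subscheme is projective over $\spf R^\square(\ov\rho)$, so it is the completion of an $\O$-flat projective $R^\square(\ov\rho)$-scheme $\mathcal M$.

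The map $\mathcal M[1/p]\to\spec R(\mu,\tau,\ov\rho)[1/p]$ is proper, and injective on $C$-points for all $C$. It is surjective on closed points by Proposition \ref{lattices}~(3) and Lemma \ref{slice}. Its target is reduced, so it is an isomorphism. Hence $[\mathcal M\otimes\F]$ pushes forward to $Z(R(\mu,\tau,\ov\rho)/\varpi)$.

On the other hand, $[\mathcal M\otimes\F]$ is the pullback to the versal ring of the class on $\W$ defining $\Tr_{\I}(a)$. Flat pullback commutes with proper pushforward, so $[\mathcal M\otimes\F]$ also pushes forward to $\Tr_{\I}(a)(\ov\rho)$. With Lemma \ref{class}, this proves the first formula.

\subsubsection{The crystalline case}

Here no regluing is needed. Replace $\I$ by $\cP=\bG_{0,0}$, and take $\cB=\cP^+$ and $\Psi=\varphi$. Use the affine Grassmannian along $Q_1$, with $Y_0=\bG\cdot Q_1^\mu$. As $\varphi(g)\equiv1$ modulo $Q_1$, there is a unique formal solution $j(g)\equiv1$ of $\varphi(g)*j(g)=1$ along $Q_1$. The closure of the family $j(g)Y_0$ gives a class $b\in\CH_N^{\cP}(\cH_{\cP})$.

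The solutions of $g'=g$ are now the Wach modules with $G$-structure whose Frobenius is in relative position $\mu$. Wach modules with $p$ inverted are tensor equivalent to crystalline representations, compatibly with Hodge types (\cite[\S III.4]{Be04}). Together with \cite{CS}, this gives the analogue of Proposition \ref{lattices}. The argument above then shows that $Z(R(\mu,\mathbf1,\ov\rho)/\varpi)=\Tr_{\cP}(b)(\ov\rho)$. It is enough to run it $\bT$-equivariantly, as $\CH^{\bG}$ injects into $\CH^{\bT}$.

Finally consider the class $u_1u_2b$ on $\cH$. The operation $u_1$ multiplies its localization by $\delta$. The operation $u_2$ replaces each fixed point by a copy of $\bG/\bB$. So $\loc(u_1u_2b)=(-1)^N\delta^{-1}\Delta(\mu)\e$. The normal bundle of $i$ is the relative cotangent bundle of $q$, so $vu=(-1)^N|W|$. By \eqref{cyclic}, we get $\Tr_{\I}(u_1u_2b)=(-1)^N|W|\Tr_{\cP}(b)$. This proves the second formula. \qed

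\section{The Breuil-Mézard conjecture}
\label{BM}

\subsection{Statement and proof of the result}

\begin{theo}
\label{main}
Let $K$ be unramified over $\Q_p$, let $G$ be split reductive with connected center, and assume $p>2h+1$. There are unique cycles $\cc_L\in Z_N$, for $L\in\Sigma$, with the following property. Let $\ov\rho:\Gamma_K\to G(\ov\F_p)$ be continuous, let $\mu$ be a regular Hodge type, and let $\tau$ be regular of depth one or trivial. Then
\[
Z(R(\mu,\tau,\ov\rho)/\varpi)=\sum_{L\in\Sigma}\,[\ov{\Theta(\tau)}\otimes V(\mu-\eta):L]\ \cc_L(\ov\rho).
\]
\end{theo}

\begin{proof}
Put $\cc_L=\cc(L)$, where $\cc$ is the map of Proposition \ref{compute}. The formula follows from that proposition, Theorem \ref{astraces} and Proposition \ref{model}~(1). The $V(\lambda)$ generate $K_0$, and by the crystalline case the $\cc(V(\lambda))$ are integral cycles. So the $\cc_L$ are integral and unique.
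\end{proof}

Taking Hilbert-Samuel multiplicities gives the numerical form of the conjecture for the same types.

\subsection{The case of $\PGL_n$}

\begin{coro}
Let $K$ be unramified and $p>2n+1$. For every $\ov\rho:\Gamma_K\to\PGL_n(\ov\F_p)$, the identities of \cite[Conjecture 5.4.1]{DR} hold, with a single family of cycles, for all regular Hodge types and all inertial types that are regular of depth one or trivial.
\end{coro}

\begin{proof}
Let $\tau$ be regular of depth one, and let $t$ be a lift of $\tau$ to $\GL_n$. The characters in $t$ have distinct restrictions to $P_K$, so no nontrivial tame twist fixes $t$. The representation used in \cite{DR} is then the restriction of $\ov{\Theta(t)}$ to $\SL_n(\F_q)$. The determinant is surjective on each maximal torus of $\GL_n(\F_q)$, so by \eqref{redtype} this restriction is $\ov{\Theta(\tau)}$. Now apply Theorem \ref{main}.
\end{proof}

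\begin{rema}
\label{higher}
The depth enters through Proposition \ref{model}~(3) and \eqref{monodromy}. For a type of depth $m>1$, the modifications would have to be made along $Q_{m+1}$, and the equation for $c(g)$ would involve a $p^{m-1}$-th root. We do not know how to separate the contributions of its different solutions.
\end{rema}

\begin{thebibliography}{LLLM}

\bibitem[Bal]{Bal} S. Balaji, \emph{$G$-valued potentially semi-stable deformation rings}, thesis, University of Chicago, 2012.

\bibitem[Bar]{Bar} R. Bartlett, \emph{Cycles relations in the affine grassmannian and applications to Breuil-Mézard for $G$-crystalline representations}, arXiv:2305.06455.

\bibitem[BLL]{BLL} R. Bartlett, B. V. Le Hung, B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.

\bibitem[BG]{BG} R. Bellovin, T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

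\bibitem[Be02]{Be02} L. Berger, \emph{Représentations $p$-adiques et équations différentielles}, Invent. Math. 148 (2002).

\bibitem[Be04]{Be04} L. Berger, \emph{Limites de représentations cristallines}, Compos. Math. 140 (2004).

\bibitem[Be08]{Be08} L. Berger, \emph{Équations différentielles $p$-adiques et $(\varphi,N)$-modules filtrés}, Astérisque 319 (2008).

\bibitem[BB]{BB} L. Berger, C. Breuil, \emph{Sur quelques représentations potentiellement cristallines de $\GL_2(\Q_p)$}, Astérisque 330 (2010).

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[BM]{BM} C. Breuil, A. Mézard, \emph{Multiplicités modulaires et représentations de $\GL_2(\Z_p)$ et de $\Gal(\ov\Q_p/\Q_p)$ en $\ell=p$}, Duke Math. J. 115 (2002).

\bibitem[CS]{CS} J.-L. Colliot-Thélène, J.-J. Sansuc, \emph{Fibrés quadratiques et composantes connexes réelles}, Math. Ann. 244 (1979).

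\bibitem[DR]{DR} A. David, S. Rozensztajn, \emph{Potentially semi-stable deformation rings for representations with values in $\PGL_n$}, arXiv preprint, 2022.

\bibitem[Dw]{Dw} B. Dwork, \emph{On the zeta function of a hypersurface}, Publ. Math. IHÉS 12 (1962).

\bibitem[EdG]{EdG} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[EG14]{EG14} M. Emerton, T. Gee, \emph{A geometric perspective on the Breuil-Mézard conjecture}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[EG23]{EG23} M. Emerton, T. Gee, \emph{Moduli stacks of étale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Studies 215, 2023.

\bibitem[FLH]{FLH} T. Feng, B. V. Le Hung, \emph{Mirror symmetry and the Breuil-Mézard conjecture}, arXiv preprint, 2023.

\bibitem[GK]{GK} T. Gee, M. Kisin, \emph{The Breuil-Mézard conjecture for potentially Barsotti-Tate representations}, Forum Math. Pi 2 (2014).

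\bibitem[Ger]{Ger} P. Gérardin, \emph{Construction de séries discrètes $p$-adiques}, Lecture Notes in Math. 462, 1975.

\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Proof of the Deligne-Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem[Ked]{Ked} K. Kedlaya, \emph{A $p$-adic local monodromy theorem}, Ann. of Math. 160 (2004).

\bibitem[Kem]{Kem} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[Kis08]{Kis08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kis09]{Kis09} M. Kisin, \emph{The Fontaine-Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).

\bibitem[LLLM]{LLLM} D. Le, B. V. Le Hung, B. Levin, S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

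\bibitem[Lin23]{Lin23} Z. Lin, \emph{Moduli stacks of generalized $\varphi$-modules}, arXiv:2304.05317.

\bibitem[Lin25]{Lin25} Z. Lin, \emph{The topological Breuil-Mézard conjecture for classical groups}, arXiv:2508.19722.

\bibitem[Lin26]{Lin26} Z. Lin, \emph{Algorithmic universal mod $p$ étale $(\varphi,\Gamma)$-modules}, arXiv:2608.01567.

\bibitem[Min]{Min} Y. Min, \emph{Classicality of derived Emerton-Gee stack II: generalised reductive groups}, arXiv:2411.12661.

\bibitem[PR]{PR} G. Pappas, M. Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. 9 (2009).

\bibitem[PZ]{PZ} G. Pappas, X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).

\bibitem[Pas]{Pas} V. Pa\v{s}k\=unas, \emph{On the Breuil-Mézard conjecture}, Duke Math. J. 164 (2015).

\bibitem[PY]{PY} D. Pham, S. Yin, \emph{On some new cases of the Breuil-Mézard conjecture for $\check G$-crystalline representations}, arXiv:2612.15926.

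\bibitem[RR]{RR} S. Ramanan, A. Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. 36 (1984).

\bibitem[Ric]{Ric} R. W. Richardson, \emph{Conjugacy classes in Lie algebras and algebraic groups}, Ann. of Math. 86 (1967).

\end{thebibliography}

\end{document}
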